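\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{subsection}

\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem*{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newtheorem*{definition}{Definition}

\newcommand\bC{\mathbb C}
\newcommand\bR{\mathbb R}
\newcommand\bZ{\mathbb Z}
\newcommand\bV{\mathbb V}
\newcommand\fa{\mathfrak a}
\newcommand\fg{\mathfrak g}
\newcommand\fp{\mathfrak p}
\newcommand\CD{\mathcal D}
\newcommand\CO{\mathcal O}
\newcommand\CP{\mathcal P}
\newcommand\CQ{\mathcal Q}
\newcommand\CU{\mathcal U}
\newcommand\al{\alpha}
\newcommand\ga{\gamma}
\newcommand\la{\lambda}
\newcommand\cha{\check\alpha}
\newcommand\oX{\overline X}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\End{\operatorname{End}}
\newcommand\Rep{\operatorname{Rep}}
\newcommand\ch{\operatorname{ch}}

\begin{document}

\title[On unitary representations of complex quantum groups]{On unitary
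representations of complex quantum groups and centralizers of compact elements}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine the unitary dual of the complex semisimple quantum groups $G_q$,
$0<q<1$, in terms of the unitary duals of complex reductive groups. If $G_q$ is
the Drinfeld double of the deformation of a simply connected compact group $K$,
then its irreducible unitary representations correspond to conjugacy classes of
pairs $(s,\pi)$, where $s\in K$ and $\pi$ is an irreducible unitary
representation, with real infinitesimal character, of the complexified
centralizer of $s$. The answer was known in type $A$, and for parameters close
to the real ones. The proof matches the signatures of the Hermitian forms for
$G_q$ and for the centralizer on every $K$-type. It follows that the unitary
dual, as a topological space, does not depend on $q$. We also obtain the
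spectrum of the universal $C^*$-algebra of the tensor category $\Rep K_q$.
\end{abstract}

\maketitle

\begin{small}
\tableofcontents
\end{small}

\section{Introduction}\label{sec:1}

\subsection{}\label{sec:1.1}
Let $K$ be a simply connected compact semisimple Lie group, $G$ its
complexification, and $0<q<1$. The Drinfeld double $G_q$ of the compact quantum
group $K_q$ is a deformation of $G$, regarded as a real group. The first example
was the quantum Lorentz group of \cite{PW}. The unitary representations of $G_q$
form the unitary Drinfeld center of the ind-completion of the tensor category
$\Rep K_q$ (\cite{NY}), and the spherical ones govern the approximation and
rigidity properties of this category and of the subfactors built from it
(\cite{PV}). This paper is concerned with the classification of the irreducible
unitary representations.

The admissible dual is known, by the work of Joseph and Letzter
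(\cite{JL,Jo}; see \cite{VY} for a complete account). Let $T\subset K$ be a
maximal torus, $P$ its character lattice, $W$ the Weyl group, and
$\fa=P\otimes\bR$. The irreducible admissible modules $\oX_q(\mu,t)$ are indexed
by the $W$-orbits on $P\times T_\bC$. The continuous parameter $t$ lies in a
complex torus, rather than in a vector space, and it has a polar decomposition
\begin{equation}\label{eq:polar}
t=s\,q^\nu,\qquad s\in T,\ \nu\in\fa .
\end{equation}
One has to decide which $\oX_q(\mu,t)$ are unitary.

Pusz (\cite{Pu}) did this for $SL(2)$, and Arano (\cite{Ar1}) for the spherical
modules of $SL(3)$. For $G_2$, a neighborhood of the trivial representation was
treated in \cite{Jn}. The most general result we know is Arano's comparison
theorem (\cite{Ar2}): if $s$ is close enough to $1$, then $\oX_q(\mu,t)$ is
unitary exactly when the representation of $G$ with parameter $(\mu,\log_qt)$
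is. In type $A$, every $s$ can be moved into the range of this theorem by the
center of $K$, and Arano obtained in this way the whole unitary dual of
$SL_q(n,\bC)$. In all the other simple types, $K$ has noncentral elements with
semisimple centralizer. They are outside the range of the comparison theorem.
Since their centralizers lie in no proper Levi subgroup, they cannot be reached
by parabolic induction either. To our knowledge, the unitary dual has remained
open in each of these types.

\subsection{}\label{sec:1.2}
For $s\in T$, let $K_s$ and $G_s$ be the centralizers of $s$ in $K$ and $G$.
They are connected, and $T$ is a maximal torus of $K_s$. Denote by
$\oX_s(\mu,\nu)$, $\mu\in P$, $\nu\in\fa$, the irreducible admissible modules of
the complex reductive group $G_s$ with real infinitesimal character, in
Zhelobenko's parameterization. A finite dimensional representation $V$ of $K$
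can be deformed to $K_q$ or restricted to $K_s$. Accordingly, we write
$$Y[V]=\Hom_{K_q}(V^*,Y),\quad\text{respectively}\quad Y[V]=\Hom_{K_s}(V^*,Y),$$
when $Y$ is a module for $G_q$, respectively $G_s$.

\begin{theorem}
Let $\mu\in P$, and let $t=sq^\nu$ be as in (\ref{eq:polar}).
\begin{enumerate}
\item For every $V$, the spaces $\oX_q(\mu,t)[V]$ and $\oX_s(\mu,\nu)[V]$ have
the same dimension.
\item $\oX_q(\mu,t)$ is Hermitian if and only if $\oX_s(\mu,\nu)$ is. If so,
normalize the two forms to be positive on the minimal types. Then, for every
$V$, they have the same signature on the spaces in (1).
\item $\oX_q(\mu,t)$ is unitary if and only if $\oX_s(\mu,\nu)$ is unitary.
\end{enumerate}
Consequently there is a bijection
\begin{equation}\label{eq:main}
\widehat{G_q}\ \longleftrightarrow\ \bigsqcup_{s\in T/W}
\{\pi\in\widehat{G_s}:\ \pi\text{ has real infinitesimal character}\}.
\end{equation}
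\end{theorem}

\noindent{\bf Remarks.}

\noindent a) The right hand side of (\ref{eq:main}) does not involve $q$. The
resulting bijections $\widehat{G_q}\to\widehat{G_{q'}}$ are homeomorphisms
(section \ref{sec:5.1}).

\noindent b) For $G=Sp(2n,\bC)$, the groups $G_s$ are products of symplectic and
general linear groups, so the theorem and \cite{Ba,Vo} give an explicit list for
$\widehat{G_q}$. The same references give the spherical unitary dual of $G_q$ in
all classical types. For $G_2$, an explicit list follows from \cite{Du2}, see
section \ref{sec:5.4}. In general, the unitarity of any given $\oX_q(\mu,t)$ can
now be decided by the algorithm of \cite{ALTV}. We prove nothing new about the
unitary duals of the groups $G_s$ themselves.

\noindent c) The case $\mu=0$ classifies the extremal completely positive
multipliers of $\Rep K_q$, in the sense of \cite{PV} (section \ref{sec:5.2}).

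\noindent d) The theorem is the analogue for $G_q$ of the reduction to real
infinitesimal character for affine Hecke algebras, due to Lusztig (\cite{Lu})
and, for unitarity, to Barbasch and Moy (\cite{BM}).

\subsection{}\label{sec:1.3}
The plan of the proof has a parallel in Ciubotaru's work \cite{Ci} on graded
Hecke algebras with unequal parameters, which builds on \cite{BC}. There, one
attaches a centralizer to the parameter of a module, reads the multiplicity
space of a $W$-type as a representation of the Weyl group of the centralizer,
and matches the intertwining operators on the two sides. The matching in
\cite{Ci} is an identity of operators, but it holds only on a limited set of
types, and so in general it gives only necessary conditions for unitarity. In
our setting the operators are different for $q<1$, but they match in the limit,
and then on all types. The steps are the following.

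\begin{enumerate}
\item The form on $\oX_q(\mu,t)[V]$ is given by a Hermitian operator $B_V(q)$ on
the weight space $V_\mu$. It is a product of rank one operators, indexed by
positive roots.
\item Keep $s$ and $\nu$ fixed and let $q\to1$. The factors for the roots outside
$G_s$ tend to Weyl group elements, and the others tend to the classical rank one
operators. So $B_V(q)$ tends to the operator $B_V(1)$ which gives the form on
$\oX_s(\mu,\nu)[V]$.
\item The rank of $B_V(q)$ is the same for all $q\in(0,1]$. Hence so is the
signature.
\end{enumerate}

Deforming $q$ to $1$ in order to compare signatures is an idea of \cite{BM}, and
it was applied to $G_q$ in \cite{Ar2}. In \cite{Ar2} it is $\log_qt$ that is kept
fixed, so that $t\to1$ and the limit is a representation of $G$. We let $t$ tend
to $s$ instead.

Most of the work is in (3). It rests on the fact that the decomposition numbers
of the Verma modules for $U_q(\fg)$, at an arbitrary highest weight and for every
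$q\in(0,1)$, are those of a centralizer $\fg_s$. For integral weights, see
\cite{AM}; weights close to the real ones are treated in \cite{Ar2}. We do not
know a reference for the general case, and we prove it by adapting Soergel's
argument (\cite{So}, in the deformed version of \cite{Fi1,Fi2}).

\subsection{}
The paper is organized as follows. Section \ref{sec:2} states the results from
the literature which we use. Section \ref{sec:3} compares the highest weight
modules of $U_q(\fg)$ and $\fg_s$. In section \ref{sec:4} we match the
intertwining operators and prove theorem \ref{sec:1.2}. Section \ref{sec:5}
contains the applications, and the example of $G_2$.

\subsection{Examples}
Here are two cases which are not covered by the earlier results.

\smallskip

\noindent (a) $G=Sp(4,\bC)$, $\mu=0$, $t=(q^{\nu_1},-q^{\nu_2})$, with
$\nu_1\ge\nu_2\ge0$. Then $G_s=SL(2,\bC)\times SL(2,\bC)$, and $\oX_q(0,t)$ is
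unitary if and only if $\nu_1\le2$. If $V$ is the five dimensional
representation, $V_0$ is a line, and
$$B_V(q)=\frac{q^2+q^{\nu_1+\nu_2}}{1+q^{2+\nu_1+\nu_2}}\cdot
\frac{q^2+q^{\nu_1-\nu_2}}{1+q^{2+\nu_1-\nu_2}}.$$
This is positive and tends to $1$, the operator on the trivial $K_s$-type. For
$t=(q^{\nu_1},q^{\nu_2})$, the same $V$ rules out all parameters with
$\nu_1-\nu_2<2<\nu_1+\nu_2$.

\smallskip

\noindent (b) $G=G_2$, and $s$ is of order three with $G_s=SL(3,\bC)$. The
trivial representation of $G_s$ corresponds to a spherical unitary
representation of $G_q$ whose $K_q$-types are those of $L^2(S^6)$. It is isolated
in the spherical unitary dual (section \ref{sec:5.3}). Its $K_q$-spectrum is that
of a conjugacy class with non-Levi centralizer. For the quantization of such
classes in classical groups by highest weight modules, see \cite{Mu}.

\section{Preliminaries}\label{sec:2}

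\subsection{}\label{sec:2.1}
Let $\Delta\supset\Delta^+\supset\Pi$ be the roots, positive roots and simple
roots of $G$, and $\rho$ the half sum of $\Delta^+$. Fix the $W$-invariant inner
product on $\fa$ for which the short roots of each simple factor have square
length $2$. We write $r_\al$ for the reflection in $\al$, and
$q_\al=q^{(\al,\al)/2}$. We identify $T_\bC$ with $\Hom(P,\bC^*)$, and for
$\xi\in\fa$ we define $q^\xi\in T_\bC$ by $q^\xi(\ga)=q^{(\xi,\ga)}$.

The roots of $G_s$ are $\Delta_s=\{\al\in\Delta:s(\al)=1\}$. Put
$\Delta_s^+=\Delta_s\cap\Delta^+$, with half sum $\rho_s$. As $K$ is simply
connected, the stabilizer $W_s$ of $s$ in $W$ is the Weyl group of $\Delta_s$
(\cite{St}).

\subsection{}\label{sec:2.2}
Let $U_q(\fg)$ be the quantized enveloping algebra, with generators
$E_\al,F_\al$ ($\al\in\Pi$) and $K_\ga$ ($\ga\in P$), and with its compact real
form. A $K_q$-module is a direct sum of finite dimensional $U_q(\fg)$-modules of
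type one. The finite dimensional $K_q$-modules correspond to the finite
dimensional representations of $K$, with the same weight multiplicities. We use
the same letter $V$ for both, and we always endow $V$ with an invariant inner
product. Let $V(\mu)$ be the irreducible one with extremal weight $\mu$.

Let $\CD$ be the convolution $*$-algebra of $G_q$ (\cite{VY}), and $C^*(G_q)$ its
universal $C^*$-completion. A $G_q$-module $Y$ is a nondegenerate $\CD$-module.
It is in particular a $K_q$-module, and it is {\it admissible} if every $Y[V]$ is
finite dimensional. It is {\it Hermitian} if it has a nondegenerate invariant
Hermitian form, and {\it unitary} if this form can be taken positive definite.
The irreducible unitary representations of $G_q$ are the completions of the
irreducible admissible unitary modules (\cite{Ar1,VY}).

For $\mu\in P$ and $t\in T_\bC$, let $X_q(\mu,t)$ be the normalized principal
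series. As a $K_q$-module it does not depend on $t$, the action of $\CD$ depends
algebraically on $t$, and
$$X_q(\mu,t)[V]=V_\mu .$$
Thus $V(\mu)^*$ occurs once. It is called the {\it minimal type}, and the
irreducible subquotient containing it is denoted by $\oX_q(\mu,t)$. The trivial
representation is $\oX_q(0,q^{2\rho})$.

\begin{theorem}[\cite{JL,Jo}; \cite{VY}, chapter 6]\
\begin{enumerate}
\item Every irreducible admissible $G_q$-module is isomorphic to some
$\oX_q(\mu,t)$. Two of these are isomorphic if and only if their parameters are
$W$-conjugate.
\item There is a nondegenerate invariant sesquilinear pairing between
$X_q(\mu,t)$ and $X_q(\mu,\bar t^{-1})$. For irreducible $V$, it induces on
$V_\mu$ a positive multiple of the inner product.
\end{enumerate}
\end{theorem}

\subsection{}\label{sec:2.3}
Let $\al\in\Pi$ and $m=\langle\mu,\cha\rangle$. Decompose $V$ under the
subalgebra $U_{q_\al}(\mathfrak{sl}_2)$ attached to $\al$, and let $V^{(n)}$ be
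the isotypic component of highest weight $n$. Let $u_\al:V_\mu\to V_{r_\al\mu}$
be the unitary part in the polar decomposition of $F_\al^{m}$ if $m\ge0$, and of
$E_\al^{-m}$ if $m\le0$. Define $A_\al(\mu,t):V_\mu\to V_{r_\al\mu}$ by
\begin{equation}\label{eq:rank1}
A_\al(\mu,t)=u_\al\prod_{k}\frac{t(\al)-q_\al^k}{1-q_\al^k\,t(\al)}
\qquad\text{on }V_\mu\cap V^{(n)},
\end{equation}
where $k$ runs over $|m|+2,|m|+4,\dots,n$.

\begin{theorem}[\cite{VY}, chapter 6; \cite{Ar2}]
If $q_\al^k\,t(\al)\ne1$ for all $k\in|m|+2\bZ_{>0}$, the operators
(\ref{eq:rank1}) define a homomorphism of $G_q$-modules
$X_q(\mu,t)\to X_q(r_\al\mu,r_\al t)$.
\end{theorem}

Up to normalization, these are the dynamical Weyl group operators of \cite{EV}.
Given $w\in W$ and a reduced expression $w=r_{\al_l}\cdots r_{\al_1}$, we denote
by $A_w(\mu,t)$ the composition of the corresponding operators, when all of them
are defined. The $j$-th factor depends on $(\mu,t)$ through
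$\langle\mu,\check\beta_j\rangle$ and $t(\beta_j)$, where
\begin{equation}\label{eq:beta}
\beta_j=r_{\al_1}\cdots r_{\al_{j-1}}\al_j .
\end{equation}
The $\beta_j$ are the positive roots made negative by $w$. On the minimal type,
the products in (\ref{eq:rank1}) are empty, so there $A_w(\mu,t)$ is an isometry.

\subsection{}\label{sec:2.4}
Fix $s\in T$, and choose $\sigma\in T$ with $\sigma^2=s^{-1}$. For $\xi\in\fa$,
let $M(\xi)$ be the Verma module for $U_q(\fg)$ with highest weight
$\sigma q^{\xi-\rho}$. Let $L(\xi)$ be its simple quotient, and $M(\xi)^\vee$ the
dual Verma module, whose socle is $L(\xi)$. For two modules $M,N$ in the category
$\CO$, let $F(M,N)$ be the largest $K_q$-module contained in $\Hom_\bC(M,N)$, for
the adjoint action. It is a $G_q$-module. Given $(\mu,\nu)$, we put
\begin{equation}\label{eq:la}
\la_1=\tfrac12(\mu-\nu),\qquad\la_2=-\tfrac12(\mu+\nu).
\end{equation}

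\begin{theorem}[\cite{JL,Jo}; \cite{VY}, chapter 6]\
\begin{enumerate}
\item $X_q(\mu,sq^\nu)\cong F(M(\la_1),M(\la_2)^\vee)$.
\item Assume $\langle\la_1,\cha\rangle\ge0$ for all $\al\in\Delta^+$. Then the
functor $F(M(\la_1),-)$ is exact on $\CO$, and every submodule of
$F(M(\la_1),N)$ has the form $F(M(\la_1),N')$, for a submodule $N'$ of $N$.
\end{enumerate}
\end{theorem}

The last assertion is usually stated as follows: for a Harish-Chandra bimodule
$Y$ with the right central character of $M(\la_1)$, the adjunction map
$Y\to F(M(\la_1),Y\otimes M(\la_1))$ is bijective, the tensor product being over
the locally finite part of $U_q(\fg)$. To get the form above for
$Y\subset F(M(\la_1),N)$, take for $N'$ the image of $Y\otimes M(\la_1)$ in $N$,
and use exactness.

\subsection{}\label{sec:2.5}
The three theorems above have classical prototypes, valid for every connected
complex reductive group (\cite{Du1,BG}). We use them for $G_s$ and its principal
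series $X_s(\mu,\nu)$, $\nu\in\fa$. Here $X_s(\mu,\nu)[V]=V_\mu$, and the trivial
representation is $\oX_s(0,2\rho_s)$. One replaces $W$ by $W_s$, the map
$t\mapsto\bar t^{-1}$ by $\nu\mapsto-\nu$, and $M(\xi)$ by the Verma module for
$\fg_s$ with highest weight $\xi-\rho_s$. For a simple root $\al$ of
$\Delta_s^+$, the operator (\ref{eq:rank1}) is replaced by
\begin{equation}\label{eq:rank1cl}
u_\al\prod_k\frac{k-\langle\nu,\cha\rangle}{k+\langle\nu,\cha\rangle}.
\end{equation}
We write $A^s_w(\mu,\nu)$, $w\in W_s$, for the compositions of these operators.
Finally, since unitary representations have bounded matrix coefficients,
\begin{equation}\label{eq:bound}
|\nu|\le2|\rho_s|\quad\text{if }\oX_s(\mu,\nu)\text{ is unitary}
\end{equation}
(\cite{BW}, chapter IV).

\section{Highest weight modules}\label{sec:3}

In this section $\CU$ denotes either $U_q(\fg)$ or $U(\fg_s)$, and $M(\xi)$,
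$L(\xi)$ are the modules from section \ref{sec:2.4}, respectively \ref{sec:2.5}.
Every argument applies to both algebras.

\subsection{}\label{sec:3.1}
Fix a coset of $P$ in $\fa$. All weights $\xi,\eta$ below lie in this coset. The
root system
$$\Delta'=\{\al\in\Delta_s:\langle\xi,\cha\rangle\in\bZ\}$$
depends only on the coset. Let $W'$ be its Weyl group. Until the end of section
\ref{sec:3}, the words dominant, regular and simple root, and the order on
weights, refer to $\Delta'\cap\Delta^+$.

\begin{theorem}
The multiplicities $[M(\xi):L(\xi')]$ are the same for $U_q(\fg)$ and for
$U(\fg_s)$, and they vanish unless $\xi'\in W'\xi$. If $\eta$ is dominant and
$x,y\in W'$, then $[M(y\eta):L(x\eta)]$ depends only on $\Delta'$, $x$, $y$, and
the stabilizer of $\eta$ in $W'$.
\end{theorem}

The proof occupies sections \ref{sec:3.2}--\ref{sec:3.5}.

\subsection{}\label{sec:3.2}
Let $R$ be the ring of formal power series in a variable $\tau\in\fa\otimes\bC$.
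We identify a root $\al$ with the element $(\al,\tau)$ of $R$. For a prime ideal
$\fp$, let $R_\fp$ be the completed localization and $k_\fp$ its residue field.
In particular $k_0$ is the field of fractions. If $A$ is one of these
$R$-algebras, we have the deformed category $\CO_A$ of $\CU\otimes A$-modules. Its
Verma modules $M_A(\xi)$ are defined by replacing $\xi$ with $\xi+\tau$ in the
highest weight.

Let $p$ be the Kostant partition function of $\Delta^+$, respectively
$\Delta_s^+$. Up to a unit, the Shapovalov determinant of $M_R(\xi)$ at depth
$\ga$ is $\prod_{\al>0}\prod_{n\ge1}d_{\al,n}^{\,p(\ga-n\al)}$, where
$$d_{\al,n}=s(\al)^{-1}q_\al^{2(\langle\xi+\tau,\cha\rangle-n)}-1,
\quad\text{respectively}\quad d_{\al,n}=\langle\xi+\tau,\cha\rangle-n$$
(\cite{DK,Jo}). Since $|s(\al)|=1$ and $0<q<1$, we find in both cases that
$d_{\al,n}$ is a unit of $R$, except when $\al\in\Delta'$ and
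$n=\langle\xi,\cha\rangle$; then it is $\al$ times a unit. Jantzen's sum formula
now gives the following linkage principle over $k=k_\fp$.

\begin{enumerate}
\item[(L)] $L_k(\xi')$ is a composition factor of $M_k(\xi)$ if and only if
$\xi'$ is obtained from $\xi$ by a sequence of steps $\zeta\mapsto r_\al\zeta$,
with $\al\in\Delta'\cap\Delta^+$, $\al\in\fp$, and
$\langle\zeta,\cha\rangle>0$.
\end{enumerate}

We also need the general properties of deformed categories $\CO$ (\cite{Fi1},
section 2). Their proofs use only the triangular decomposition of $\CU$ and (L).

\begin{enumerate}
\item[(a)] $\CO_{R_\fp}$ is a direct sum of blocks, indexed by the orbits of the
group generated by the $r_\al$ with $\al\in\Delta'\cap\fp$.
\item[(b)] $L_k(\xi)$ has a projective cover $\CP_{R_\fp}(\xi)$. It has a Verma
flag, and $(\CP_{R_\fp}(\xi):M_{R_\fp}(\xi'))=[M_k(\xi'):L_k(\xi)]$.
\item[(c)] Base change preserves projectivity. If $\CP$ is projective and $M$ has
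a Verma flag, then $\Hom(\CP,M)$ is free of finite rank and commutes with base
change. For $M=M(\xi)$, its rank is $(\CP:M(\xi))$.
\end{enumerate}

\begin{lemma}
If $\xi^-$ is the lowest weight in the block of $\xi$ over $R_\fp$, then
$[M_k(\xi):L_k(\xi^-)]=1$.
\end{lemma}

\begin{proof}
By (L), $M_k(\xi^-)$ is simple and the multiplicity is not zero. If it were at
least $2$, we would have $p(\ga+\xi-\xi^-)\ge2p(\ga)$ for all $\ga$. But $p$ has
polynomial growth.
\end{proof}

\subsection{}\label{sec:3.3}
From now on, modules without a subscript are over $R$. The blocks of $\CO_R$ are
indexed by the orbits $W'\eta$, with $\eta$ dominant. Let $\CQ_\eta$ be the
projective cover attached to the lowest weight in $W'\eta$. By lemma
\ref{sec:3.2}, it contains each Verma module of the block exactly once. Over
$k_0$ the Verma modules are simple and projective, so
$\CQ_\eta\otimes k_0=\bigoplus_{\xi\in W'\eta}M_{k_0}(\xi)$. Therefore
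$Z_\eta=\End(\CQ_\eta)$ is a subring of $\prod_{\xi\in W'\eta}k_0$.

\begin{proposition}
$Z_\eta=\{(z_\xi)\in\prod_{\xi\in W'\eta}R:\ z_\xi\equiv z_{r_\al\xi}
\bmod\al\text{ for all }\al\in\Delta'\}.$
\end{proposition}

\begin{proof}
By (c), $Z_\eta$ is free over the normal domain $R$. So it is enough to compute
$Z_\eta\otimes R_\fp=\End(\CQ_\eta\otimes R_\fp)$ for $\fp$ of height one. By (a),
this is a product over the blocks of $\CO_{R_\fp}$. A block with one weight
contributes $R_\fp$. Any other block has two weights $\xi>r_\al\xi$, and then
$\fp=(\al)$, $\al\in\Delta'$. By (b) and lemma \ref{sec:3.2}, the corresponding
summand of $\CQ_\eta\otimes R_\fp$ is $\CP_{R_\fp}(r_\al\xi)$. Its endomorphism
ring is a local subalgebra of rank two in $R_\fp\times R_\fp$. Hence it is
$\{(a,b):a\equiv b\bmod\al^n\}$ for some $n\ge1$.

To see that $n=1$, we use the center of $\CU$. For each $f\in\bC[P]^W$, there is
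a central element of $U_q(\fg)$ which acts on $M(\xi)$ by $\phi(\xi+\tau)$, where
$\phi(\zeta)=f(s^{-1}q^{2\zeta})$. For $U(\fg_s)$, we may take for $\phi$ any
$W_s$-invariant polynomial. In both cases $\phi$ is $W_s$-invariant, so
$$\phi(\xi+\tau)-\phi(r_\al\xi+\tau)=\phi(\xi+\tau)-\phi(\xi+r_\al\tau)
\equiv\langle\tau,\cha\rangle\,\partial_\al\phi(\xi+\tau)\mod\al^2 .$$
As $\langle\xi,\cha\rangle\ne0$, the point $s^{-1}q^{2(\xi+\tau)}$, respectively
$\xi+\tau$, is regular for $\Delta$, respectively $\Delta_s$, when $\tau$ is
generic in the hyperplane $\al=0$. At a regular point, the differentials of the
invariants span the cotangent space. So $\partial_\al\phi(\xi+\tau)\notin\fp$ for
some $\phi$, and $n=1$.
\end{proof}

\subsection{}\label{sec:3.4}
Let $\bV_\eta=\Hom(\CQ_\eta,-)$, an exact functor from the block $W'\eta$ to
$Z_\eta$-modules. If $M$ has a Verma flag, then $(M:M(\xi))$ is the dimension of
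the $\xi$-component of $\bV_\eta M\otimes k_0$.

\begin{proposition}
$\bV_\eta$ is fully faithful on modules with a Verma flag.
\end{proposition}

\begin{proof}
Let $M,N$ have Verma flags. Over $k_0$ the functor is an equivalence. So it is
faithful, and a $Z_\eta$-linear map $g:\bV_\eta M\to\bV_\eta N$ comes from a
unique $f:M\otimes k_0\to N\otimes k_0$. The weight spaces of $M$ and $N$ are free
over $R$. Hence it suffices to show that $f$ has no pole along a prime
$\fp=(\varpi)$ of height one.

Suppose $f$ has a pole of order $d>0$; the order is finite because $M$ is
finitely generated. Put $k=k_\fp$. Then $\varpi^df$ reduces to a nonzero map
$\bar f:M\otimes k\to N\otimes k$. By (c), the exact functor
$\Hom(\CQ_\eta\otimes k,-)$ takes $\bar f$ to the reduction of $\varpi^dg$, which
is zero. So this functor kills the image of $\bar f$.

Let $L$ be a simple submodule of the image. It embeds in one of the Verma
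subquotients of $N\otimes k$. The negative part of $\CU\otimes k$ is a domain, so
$L$ is itself a Verma module $M_k(\xi)$. By (c),
$\dim\Hom(\CQ_\eta\otimes k,L)=(\CQ_\eta:M(\xi))=1$, a contradiction.
\end{proof}

\subsection{}\label{sec:3.5}
Choose a regular dominant $\eta_0$ in our coset, and let $\eta$ be dominant. Put
$V=V(\eta-\eta_0)$, restricted to $\fg_s$ in the classical case. Tensoring with
$V$ and $V^*$, and projecting to the blocks, we get biadjoint exact functors
$\mathsf T_\eta$, from the block of $\eta_0$ to that of $\eta$, and
$\mathsf T^\eta$, in the other direction. They preserve projectives and Verma
flags.

For $y\in W'$ we have $|y\eta-\eta_0|\ge|\eta-\eta_0|$, with equality only if
$y\eta=\eta$. Hence, if $x\in W'$ and $\ga$ is a weight of $V$, then
$x\eta_0+\ga\in W'\eta$ if and only if $\ga=x(\eta-\eta_0)$, and this weight has
multiplicity one. It follows that $\mathsf T_\eta M(x\eta_0)=M(x\eta)$, and that
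the Verma flag of $\mathsf T^\eta M(x\eta)$ consists of the $M(y\eta_0)$ with
$y\eta=x\eta$, each taken once.

In particular, the projective module $\mathsf T^\eta\CQ_\eta$ contains every
Verma module of its block once. The lowest one occurs in no indecomposable
projective other than $\CQ_{\eta_0}$, so
$\mathsf T^\eta\CQ_\eta\cong\CQ_{\eta_0}$. Working over $k_0$, we see that the
induced homomorphism $Z_\eta\to Z_{\eta_0}$ sends $z$ to the element whose
$x\eta_0$-component is $z_{x\eta}$. By adjunction and proposition \ref{sec:3.4},
for modules with Verma flags we obtain
\begin{equation}\label{eq:trans}
\begin{aligned}
\bV_\eta\mathsf T_\eta M&=\Hom(\mathsf T^\eta\CQ_\eta,M)
=(\bV_{\eta_0}M)|_{Z_\eta},\\
\bV_{\eta_0}\mathsf T^\eta N&=\Hom(\mathsf T_\eta\CQ_{\eta_0},N)
=\Hom_{Z_\eta}(Z_{\eta_0},\bV_\eta N).
\end{aligned}
\end{equation}

For each simple root $\al$ of $\Delta'$, our coset contains a dominant
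$\eta_\al$ with stabilizer $\{1,r_\al\}$ in $W'$. Indeed
$\langle P,\cha\rangle=\bZ$, so the coset meets the hyperplane orthogonal to
$\al$. Then one adds a large element of $P$ which is orthogonal to $\al$ and
positive on the other simple coroots of $\Delta'$. Put
$\theta_\al=\mathsf T^{\eta_\al}\mathsf T_{\eta_\al}$.

\begin{proof}[Proof of theorem \ref{sec:3.1}]
The vanishing is part of (L). Let $x=r_{\al_1}\cdots r_{\al_l}$ be a reduced
expression in $W'$. The module $M(\eta_0)$ is projective by (b), and therefore so
is
$$N=\mathsf T_\eta\,\theta_{\al_l}\cdots\theta_{\al_1}M(\eta_0).$$
Its Verma flag contains $M(x\eta)$. All its terms have the form $M(y\eta)$, with
$y\le x$ in the Bruhat order, and so $y\eta\ge x\eta$. By (b), the
indecomposable summands of $N$ which contain $M(x\eta)$ are isomorphic to
$\CP(x\eta)$.

The module $\bV_{\eta_0}M(\eta_0)$ is $R$, with $Z_{\eta_0}$ acting through its
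$\eta_0$-component. By (\ref{eq:trans}), $\bV_\eta N$ is obtained from it by a
sequence of restrictions and coinductions between the rings of proposition
\ref{sec:3.3}. Thus $\bV_\eta N$ is the same for the two algebras $\CU$, and it
depends only on $\Delta'$, the word for $x$, and the stabilizer of $\eta$. By
proposition \ref{sec:3.4} and the Krull-Schmidt theorem over the complete local
ring $R$, we can recognize $\bV_\eta\CP(x\eta)$: it is any indecomposable summand
of $\bV_\eta N$ whose $x\eta$-component over $k_0$ is nonzero. The dimension of
its $y\eta$-component is $(\CP(x\eta):M(y\eta))$, and by (b) this is the
multiplicity in the theorem.
\end{proof}

\section{Hermitian forms}\label{sec:4}

From here on, dominance refers to $\Delta^+$ again.

\subsection{}\label{sec:4.1}
Define integers $c(\xi,\ga)$ by the identity
$L(\xi)=\sum_\ga c(\xi,\ga)\,M(\xi-\ga)$ in the Grothendieck group. By theorem
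\ref{sec:3.1}, they are the same for $U_q(\fg)$ and for $\fg_s$.

\begin{definition}
The pair $(\mu,\nu)$ is called {\it adapted} if, in the notation (\ref{eq:la}),
$\la_1$ is dominant and $\langle\la_2,\cha\rangle\le0$ for every
$\al\in\Delta^+$ orthogonal to $\la_1$.
\end{definition}

Every pair is $W$-conjugate to an adapted one.

\begin{proposition}
Assume $(\mu,\nu)$ is adapted, and $t=sq^\nu$. Then $\oX_q(\mu,t)$ is the unique
irreducible submodule of $X_q(\mu,t)$, and in the Grothendieck group
\begin{equation}\label{eq:char}
\oX_q(\mu,t)=\sum_\ga c(\la_2,\ga)\,X_q(\mu+\ga,tq^\ga).
\end{equation}
The term $\ga=0$ has coefficient $1$, and $|\mu+\ga|>|\mu|$ for all the other
nonzero terms. The same statements hold for $G_s$, with
$\oX_s(\mu,\nu)=\sum_\ga c(\la_2,\ga)\,X_s(\mu+\ga,\nu+\ga)$.
\end{proposition}

\begin{proof}
Put $Y=F(M(\la_1),L(\la_2))$. By theorem \ref{sec:2.4}, $Y$ is a submodule of
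$X_q(\mu,t)$, and its class is the right hand side of (\ref{eq:char}).

Let $\ga\ne0$ and $c(\la_2,\ga)\ne0$. By (L), $\la_2-\ga$ is obtained from $\la_2$
by a sequence of reflections, each of which subtracts a positive multiple of a
positive root. The first of these roots, $\al$, has
$\langle\la_2,\cha\rangle>0$. Since the pair is adapted,
$\langle\la_1,\cha\rangle>0$. As $|\la_2-\ga|=|\la_2|$ and $\mu=\la_1-\la_2$, we
get
$$|\mu+\ga|^2-|\mu|^2=2(\la_1,\ga)>0 .$$
So $\mu+\ga$ is not a weight of $V(\mu)$, and $Y$ contains the minimal type of
$X_q(\mu,t)$.

Every nonzero submodule of $M(\la_2)^\vee$ contains $L(\la_2)$. By theorem
\ref{sec:2.4}(2), every nonzero submodule of $X_q(\mu,t)$ then contains $Y$. Hence
$Y$ is irreducible, and $Y=\oX_q(\mu,t)$. The proof for $G_s$ is identical.
\end{proof}

\begin{corollary}
Part (1) of theorem \ref{sec:1.2} holds.
\end{corollary}

\begin{proof}
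Neither dimension changes if we conjugate $(\mu,s,\nu)$ by an element of $W$. So
we may assume that $(\mu,\nu)$ is adapted. Then both dimensions are equal to
$\sum_\ga c(\la_2,\ga)\dim V_{\mu+\ga}$.
\end{proof}

\subsection{}\label{sec:4.2}
Next we express the Hermitian form through an intertwining operator.

\begin{lemma}
If $-\nu$ is dominant, then $\oX_q(\mu,t)$ is the unique irreducible submodule of
$X_q(\mu,t)$. If $\nu$ is dominant, it is the unique irreducible quotient. The
same holds for $G_s$.
\end{lemma}

\begin{proof}
Assume that $-\nu=\la_1+\la_2$ is dominant. Choose $y\in W$ such that
$(y\mu,y\nu)$ is adapted. If $\beta>0$ and $y\beta<0$, then
$\langle\la_1,\check\beta\rangle\le0$, and so
$\langle\la_2,\check\beta\rangle\ge0$. Therefore
$|\langle\nu,\check\beta\rangle|\le|\langle\mu,\check\beta\rangle|$. Since
$|t(\beta)|=q_\beta^{\langle\nu,\check\beta\rangle}$, no factor in
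(\ref{eq:rank1}) has a zero or a pole. Thus $A_y(\mu,t)$ is an isomorphism onto
$X_q(y\mu,yt)$, and proposition \ref{sec:4.1} applies. The second assertion
follows by theorem \ref{sec:2.2}(2). For $G_s$ one argues in the same way, with
$\Delta_s$ and $W_s$ in place of $\Delta$ and $W$.
\end{proof}

By theorem \ref{sec:2.2}, the Hermitian dual of $\oX_q(\mu,t)$ is
$\oX_q(\mu,sq^{-\nu})$. So $\oX_q(\mu,t)$ is Hermitian if and only if there is
$w\in W$ with
\begin{equation}\label{eq:herm}
w\mu=\mu,\qquad ws=s,\qquad w\nu=-\nu .
\end{equation}
The second condition says that $w\in W_s$. Hence (\ref{eq:herm}) is also the
condition for $\oX_s(\mu,\nu)$ to be Hermitian.

Assume that it holds. After conjugating, we may also assume that $\nu$ is
dominant. Then $|t(\beta)|\le1$ for all $\beta>0$, so the operator
$$A_w(\mu,t):X_q(\mu,t)\to X_q(\mu,\bar t^{-1})$$
is defined. It acts on the minimal type by a scalar of absolute value $1$. We
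divide by this scalar, and call $B_V(q)$ the resulting endomorphism of $V_\mu$.
In the same way, we normalize $A_w^s(\mu,\nu)$ to be $1$ on the minimal
$K_s$-type, and call $B_V(1)$ the resulting endomorphism of $V_\mu$.

\begin{proposition}
The operators $B_V(q)$, $0<q\le1$, are Hermitian. The rank and the signature of
$B_V(q)$ are the dimension and the signature of $\oX_q(\mu,t)[V]$ if $q<1$, and
of $\oX_s(\mu,\nu)[V]$ if $q=1$. Here the invariant forms are normalized as in
theorem \ref{sec:1.2}.
\end{proposition}

\begin{proof}
By the lemma, the source of $A_w(\mu,t)$ is generated by its minimal type, while
the minimal type of the target generates an irreducible submodule. So the image
is $\oX_q(\mu,t)$. Composing the normalized operator with the pairing of theorem
\ref{sec:2.2}(2), we get an invariant sesquilinear form on $X_q(\mu,t)$. Its left
and right radicals are both equal to the maximal submodule, so it descends to
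$\oX_q(\mu,t)$. It is positive on the minimal type. By Schur's lemma, it is the
normalized Hermitian form. The case $q=1$ is the same.
\end{proof}

\subsection{Matching of intertwining operators}\label{sec:4.3}
We keep $\mu,s,\nu,w$ fixed and vary $q$. The modules $V$ for the various
$q\in(0,1]$ can be realized on one Hilbert space, with fixed weight spaces, in
such a way that $E_\al$ and $F_\al$ depend continuously on $q$ and become
Chevalley generators of $\fg$ at $q=1$. To see this, take a weight basis of
Lusztig's integral form of $V$. In this basis, the generators and the invariant
inner product are continuous in $q$, and one orthonormalizes each weight space.
The projections onto the $V^{(n)}$ and the operators $u_\al$ are then continuous
too.

\begin{proposition}
The function $q\mapsto B_V(q)$ is continuous on $(0,1]$.
\end{proposition}

\begin{proof}
Only $q=1$ needs an argument. For a root $\beta$ and $x\ge0$, define an operator
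$a_\beta(x)$ on the $K$-module $V$ as follows. On the vectors of weight $m$ in the
isotypic component of highest weight $n$, for the subgroup $SU(2)$ attached to
$\beta$, it is the scalar
$$\prod_k\frac{x-k}{x+k},\qquad k=|m|+2,\,|m|+4,\dots,n .$$
It preserves the weight spaces. If $g\in K$ normalizes $T$ and represents
$y\in W$, then $g\,a_\beta(x)\,g^{-1}=a_{y\beta}(x)$.

Let $\al$ be simple, and let $g_\al=\exp(E_\al)\exp(-F_\al)\exp(E_\al)\in K$ be
the usual lift of $r_\al$. It acts on $V_\mu\cap V^{(n)}$ by
$\pm(-1)^{(n-|m|)/2}u_\al$, where the sign $\pm$ depends only on
$m=\langle\mu,\cha\rangle$. Note that $(n-|m|)/2$ is the number of factors in
(\ref{eq:rank1}). Thus the classical operator (\ref{eq:rank1cl}) is
$\pm g_\al a_\al(\langle\nu,\cha\rangle)$. On the other hand, for $|z|=1$ and
$x\ge0$,
\begin{equation}\label{eq:limit}
\lim_{q\to1}\frac{zq_\al^x-q_\al^k}{1-zq_\al^{k+x}}=
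\begin{cases}\dfrac{k-x}{k+x},&z=1,\\[6pt]-1,&z\ne1 .\end{cases}
\end{equation}

Let $w=r_{\al_l}\cdots r_{\al_1}$ be the reduced expression in $W$ which defines
$A_w$, let $\beta_j$ be as in (\ref{eq:beta}), and put
$x_j=\langle\nu,\check\beta_j\rangle$. By (\ref{eq:limit}), the $j$-th factor of
$A_w(\mu,sq^\nu)$ tends to $\pm g_{\al_j}a_{\al_j}(x_j)$ if $\beta_j\in\Delta_s$,
and to $\pm g_{\al_j}$ otherwise. Let $j_1<\dots<j_h$ be the indices with
$\beta_j\in\Delta_s$. Moving the $g_{\al_j}$ to the left, we find that on $V_\mu$
\begin{equation}\label{eq:match}
\lim_{q\to1}A_w(\mu,sq^\nu)=\pm\,g\;a_{\beta_{j_h}}(x_{j_h})\cdots
a_{\beta_{j_1}}(x_{j_1}).
\end{equation}
Here $g\in K$ is a lift of $w$, and neither $g$ nor the sign depends on $V$.

The reduced expression is a gallery from the dominant chamber $C$ to $w^{-1}C$,
which crosses the walls $\beta_1,\dots,\beta_l$ in this order. Now forget the
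walls which do not belong to $\Delta_s$. As $w\in W_s$, what remains is a gallery
from the dominant chamber $C_s$ of $\Delta_s$ to $w^{-1}C_s$. It crosses the
distinct walls $\beta_{j_1},\dots,\beta_{j_h}$, so it is a reduced expression of
$w$ in $W_s$. If we compute $A^s_w(\mu,\nu)$ from this expression, we obtain the
right hand side of (\ref{eq:match}), with a possibly different sign and a
different lift $g'\in K_s$ of $w$. The element $g^{-1}g'$ lies in $T$, and it acts
on $V_\mu$ by a scalar which does not depend on $V$.

It follows that $B_V(q)\to\kappa B_V(1)$, with $\kappa$ independent of $V$. Take
$V=V(\mu)$. The line $V_\mu$ is extremal for $K_s$ as well as for $K$, so
$B_V(q)=1$ for all $q\in(0,1]$. Hence $\kappa=1$.
\end{proof}

\subsection{Proof of theorem \ref{sec:1.2}}\label{sec:4.4}
Part (1) is corollary \ref{sec:4.1}, and the first assertion of (2) was noted
after (\ref{eq:herm}). In the Hermitian case, proposition \ref{sec:4.2} and part
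(1), applied for every $q$, show that the rank of $B_V(q)$ is
$\dim\oX_s(\mu,\nu)[V]$ for all $q\in(0,1]$. By proposition \ref{sec:4.3}, the
$B_V(q)$ form a continuous family of Hermitian operators of constant rank. Their
signature is therefore constant, and this proves (2).

Every irreducible representation of $K_s$ occurs in the restriction of some
$V^*$. So, for both groups, unitarity means that $B_V$ is positive semidefinite
for all $V$, and (3) follows from (2). Finally, the $W$-orbits of triples
$(\mu,s,\nu)$ correspond to the choice of $s\in T/W$ together with a $W_s$-orbit of
pairs $(\mu,\nu)$. This gives (\ref{eq:main}). \qed

\section{Applications and an example}\label{sec:5}

\subsection{The Fell topology}\label{sec:5.1}
Let $q,q'\in(0,1)$. By theorem \ref{sec:1.2}, the rule
$\oX_q(\mu,sq^\nu)\mapsto\oX_{q'}(\mu,s(q')^\nu)$ defines a bijection
$\Phi:\widehat{G_q}\to\widehat{G_{q'}}$, which preserves the multiplicities of all
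types.

\begin{proposition}
$\Phi$ is a homeomorphism.
\end{proposition}

\begin{proof}
Both spaces are second countable, and $q,q'$ play symmetric roles. So it suffices
to show that if $Y_n\to Y$, then $\Phi Y_n\to\Phi Y$ along a subsequence. Choose
an irreducible $V$ with $Y[V]\ne0$, and let $e\in\CD$ be the projection onto the
type $V^*$. For an admissible module $X$, let $\Theta_X$ be the trace of $e\CD e$
on $eX$. The nonzero traces of irreducible modules are linearly independent.

The trace of $X_q(\mu,t)$ is a regular function of $t$, and it vanishes unless
$\mu$ is a weight of $V$. It depends only on the $W$-orbit of $(\mu,t)$, because
the operators (\ref{eq:rank1}) are invertible for generic $t$. By descending
induction on $|\mu|$, we can therefore invert (\ref{eq:char}), and write the trace
of $X_q(\mu,sq^\nu)$ as a combination of traces of irreducible modules. By theorem
\ref{sec:3.1}, the coefficients do not depend on $q$.

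For large $n$ we have $eY_n\ne0$. Let $(\mu_n,s_n,\nu_n)$ be parameters for $Y_n$,
with $(\mu_n,\nu_n)$ adapted. The $\mu_n$ are weights of $V$, and the $\nu_n$ are
bounded, by (\ref{eq:bound}). After passing to a subsequence, we may assume that
$s_n$ and $\nu_n$ converge, and that $\mu_n$, the root system $\Delta'$ of
$\la_2$, and the integers $\langle\la_2,\cha\rangle$, $\al\in\Delta'$, are
constant. By theorem \ref{sec:3.1}, the coefficients in (\ref{eq:char}) are then
constant. Hence $\Theta_{Y_n}$ converges to a combination of traces of irreducible
modules, and $\Theta_{\Phi Y_n}$ converges to the same combination for $q'$.

The $eY_n$ are irreducible representations of $eC^*(G_q)e$ of bounded dimension.
Along a further subsequence, and in suitable orthonormal bases, they converge to
a representation $\pi_\infty$. An irreducible representation $\pi$ is a limit of
this subsequence if and only if $\|\pi(a)\|\le\|\pi_\infty(a)\|$ for all $a$, that
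is, if and only if $\pi$ is a constituent of $\pi_\infty$. Moreover the dual of
$eC^*(G_q)e$ is an open subset of $\widehat{G_q}$. So $Y_n\to Y$ means that
$\Theta_Y$ has a nonzero coefficient in $\lim\Theta_{Y_n}$. The same criterion
for $q'$ shows that $\Phi Y_n\to\Phi Y$ along a subsequence.
\end{proof}

\subsection{The category $\Rep K_q$}\label{sec:5.2}
The fusion algebra of $\Rep K_q$ is $\bC[P]^W$, and its characters are the maps
$V\mapsto\ch_V(t)$, $t\in T_\bC/W$. Popa and Vaes defined a universal
$C^*$-completion of the fusion algebra. By \cite{PV,NY}, it is the corner of
$C^*(G_q)$ given by the trivial $K_q$-type, and its states correspond to the
normalized completely positive multipliers of the category. The fusion algebra
acts on the spherical vector of $\oX_q(0,t)$ by the character $t$ (\cite{Ar1}). So
theorem \ref{sec:1.2} gives the following.

\begin{corollary}
The spectrum of the universal $C^*$-algebra of $\Rep K_q$ is
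$$\Omega_q=\{sq^\nu:\ s\in T,\ \nu\in\fa,\ \oX_s(0,\nu)\text{ is unitary}\}/W
\ \subset\ T_\bC/W .$$
The extremal normalized completely positive multipliers are the functions
$V\mapsto\ch_V(t)/\ch_V(q^{2\rho})$, $t\in\Omega_q$. Up to isomorphism, the
$C^*$-algebra does not depend on $q$.
\end{corollary}

\subsection{Isolated points}\label{sec:5.3}
For each $s$, the trivial representation of $G_s$ gives a point $sq^{2\rho_s}$ of
$\Omega_q$. By theorem \ref{sec:1.2}(1), the corresponding representation of $G_q$
has the same types as $L^2(K/K_s)$.

\begin{proposition}
If $G_s$ is semisimple and has no factor of type $A_1$, then $sq^{2\rho_s}$ is
isolated in $\Omega_q$.
\end{proposition}

\begin{proof}
Let $s'q^{\nu'}$ be a point of $\Omega_q$ close to $sq^{2\rho_s}$. If $s'\ne s$,
then $\Delta_{s'}$ is a proper Levi subsystem of $\Delta_s$, because $\Delta_s$
spans $\fa$. By (\ref{eq:bound}), $|\nu'|\le2|\rho_{s'}|<2|\rho_s|$. There are
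finitely many subsystems, so this is impossible when $\nu'$ is close enough to
$2\rho_s$. Hence $s'=s$, and then $\nu'=2\rho_s$ because $G_s$ has Kazhdan's
property (T).
\end{proof}

For $s=1$ this is the property (T) of $\Rep K_q$ proved in \cite{Ar2}. Noncentral
examples are $SL(3)\subset G_2$, $Spin(9)\subset F_4$, and
$Sp(2a)\times Sp(2b)\subset Sp(2a+2b)$ with $a,b\ge2$.

\subsection{An example: type $G_2$}\label{sec:5.4}
For a root $\al$, put
$$I_\al(\mu)=\begin{cases}\{x\al/2:\ -2\le x\le2\},&\langle\mu,\cha\rangle=0,\\
\{0\},&\langle\mu,\cha\rangle\ne0 .\end{cases}$$
The following is theorem \ref{sec:1.2} combined with the known unitary duals of
the centralizers (\cite{Du2,Vo}).

\begin{proposition}
For $G$ of type $G_2$, the module $\oX_q(\mu,sq^\nu)$ is unitary precisely in the
cases listed in table \ref{table:G2}.
\end{proposition}

\begin{table}[h]
\caption{Unitary dual of the complex quantum group of type $G_2$}
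\label{table:G2}
\begin{tabular}{|c|c|l|}
\hline
$\Delta_s$ & $G_s$ & {\bf Unitary parameters}\\
\hline
$\emptyset$ & $T_\bC$ & $\nu=0$\\
\hline
$\{\pm\al\}$ & $GL(2,\bC)$ & $\nu\in I_\al(\mu)$\\
\hline
$\{\pm\al,\pm\beta\}$, $\al\perp\beta$ & $SO(4,\bC)$ &
$\nu\in I_\al(\mu)+I_\beta(\mu)$\\
\hline
long roots & $SL(3,\bC)$ & $\nu\in\bigcup_{\al\in\Delta_s}I_\al(\mu)$, or\\
 & & $\mu=0$ and $\nu\in W_s\cdot2\rho_s$\\
\hline
$\Delta$ & $G_2$ & the parameters in \cite{Du2} with $\nu$ real\\
\hline
\end{tabular}
\end{table}

\begin{thebibliography}{ALTV}

\bibitem[ALTV]{ALTV} J. Adams, M. van Leeuwen, P. Trapa, D. Vogan,
{\it Unitary representations of real reductive groups}, Ast\'erisque {\bf 417}
(2020).

\bibitem[AM]{AM} H. H. Andersen, V. Mazorchuk, {\it Category $\mathcal O$ for
quantum groups}, J. Eur. Math. Soc. {\bf 17} (2015), 405--431.

\bibitem[Ar1]{Ar1} Y. Arano, {\it Unitary spherical representations of Drinfeld
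doubles}, J. Reine Angew. Math. {\bf 742} (2018), 157--186.

\bibitem[Ar2]{Ar2} Y. Arano, {\it Comparison of unitary duals of Drinfeld doubles
and complex semisimple Lie groups}, Comm. Math. Phys. {\bf 351} (2017),
1137--1147.

\bibitem[Ba]{Ba} D. Barbasch, {\it The unitary dual for complex classical Lie
groups}, Invent. Math. {\bf 96} (1989), 103--176.

\bibitem[BC]{BC} D. Barbasch, D. Ciubotaru, {\it Whittaker unitary dual of affine
graded Hecke algebras of type $E$}, Compos. Math. {\bf 145} (2009), 1563--1616.

\bibitem[BM]{BM} D. Barbasch, A. Moy, {\it Reduction to real infinitesimal
character in affine Hecke algebras}, J. Amer. Math. Soc. {\bf 6} (1993),
611--635.

\bibitem[BG]{BG} J. Bernstein, S. Gelfand, {\it Tensor products of finite and
infinite dimensional representations of semisimple Lie algebras}, Compositio
Math. {\bf 41} (1980), 245--285.

\bibitem[BW]{BW} A. Borel, N. Wallach, {\it Continuous cohomology, discrete
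subgroups, and representations of reductive groups}, second edition, Amer. Math.
Soc., 2000.

\bibitem[Ci]{Ci} D. Ciubotaru, {\it On unitary unipotent representations of
$p$-adic groups and affine Hecke algebras with unequal parameters}, Represent.
Theory {\bf 12} (2008), 453--498; arXiv:0810.5366.

\bibitem[DK]{DK} C. De Concini, V. Kac, {\it Representations of quantum groups at
roots of $1$}, Progr. Math. {\bf 92}, Birkh\"auser, 1990, 471--506.

\bibitem[Du1]{Du1} M. Duflo, {\it Repr\'esentations irr\'eductibles des groupes
semi-simples complexes}, Lecture Notes in Math. {\bf 497}, Springer, 1975,
26--88.

\bibitem[Du2]{Du2} M. Duflo, {\it Repr\'esentations unitaires irr\'eductibles des
groupes simples complexes de rang deux}, Bull. Soc. Math. France {\bf 107}
(1979), 55--96.

\bibitem[EV]{EV} P. Etingof, A. Varchenko, {\it Dynamical Weyl groups and
applications}, Adv. Math. {\bf 167} (2002), 74--127.

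\bibitem[Fi1]{Fi1} P. Fiebig, {\it Centers and translation functors for the
category $\mathcal O$ over Kac-Moody algebras}, Math. Z. {\bf 243} (2003),
689--717.

\bibitem[Fi2]{Fi2} P. Fiebig, {\it The combinatorics of category $\mathcal O$ over
symmetrizable Kac-Moody algebras}, Transform. Groups {\bf 11} (2006), 29--49.

\bibitem[Jn]{Jn} C. Jones, {\it Quantum $G_2$ categories have property (T)},
Internat. J. Math. {\bf 27} (2016), 1650015.

\bibitem[Jo]{Jo} A. Joseph, {\it Quantum groups and their primitive ideals},
Springer, 1995.

\bibitem[JL]{JL} A. Joseph, G. Letzter, {\it Verma module annihilators for
quantized enveloping algebras}, Ann. Sci. \'Ecole Norm. Sup. {\bf 28} (1995),
493--526.

\bibitem[Lu]{Lu} G. Lusztig, {\it Affine Hecke algebras and their graded
version}, J. Amer. Math. Soc. {\bf 2} (1989), 599--635.

\bibitem[Mu]{Mu} A. Mudrov, {\it Non-Levi closed conjugacy classes of
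$SP_q(2n)$}, Comm. Math. Phys. {\bf 317} (2013), 317--345.

\bibitem[NY]{NY} S. Neshveyev, M. Yamashita, {\it Drinfeld center and
representation theory for monoidal categories}, Comm. Math. Phys. {\bf 345}
(2016), 385--434.

\bibitem[PW]{PW} P. Podle\'s, S. L. Woronowicz, {\it Quantum deformation of
Lorentz group}, Comm. Math. Phys. {\bf 130} (1990), 381--431.

\bibitem[PV]{PV} S. Popa, S. Vaes, {\it Representation theory for subfactors,
$\lambda$-lattices and $C^*$-tensor categories}, Comm. Math. Phys. {\bf 340}
(2015), 1239--1280.

\bibitem[Pu]{Pu} W. Pusz, {\it Irreducible unitary representations of quantum
Lorentz group}, Comm. Math. Phys. {\bf 152} (1993), 591--626.

\bibitem[So]{So} W. Soergel, {\it Kategorie $\mathcal O$, perverse Garben und
Moduln \"uber den Koinvarianten zur Weylgruppe}, J. Amer. Math. Soc. {\bf 3}
(1990), 421--445.

\bibitem[St]{St} R. Steinberg, {\it Torsion in reductive groups}, Adv. Math.
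{\bf 15} (1975), 63--92.

\bibitem[Vo]{Vo} D. Vogan, {\it The unitary dual of $GL(n)$ over an archimedean
field}, Invent. Math. {\bf 83} (1986), 449--505.

\bibitem[VY]{VY} C. Voigt, R. Yuncken, {\it Complex semisimple quantum groups and
representation theory}, Lecture Notes in Math. {\bf 2264}, Springer, 2020.

\end{thebibliography}

\end{document}
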